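\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1: #2.}}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Rq}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Soliton resolution for the 3D ZK equation]{Soliton resolution for the three-dimensional Zakharov--Kuznetsov equation with cylindrical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

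\begin{document}

\begin{abstract}
We prove that every cylindrically symmetric $H^1$ solution of the three-dimensional Zakharov--Kuznetsov equation converges, in the regions $x_1>\beta t$ with $\beta>0$, to a finite sum of decoupled solitons. The convergence is in $H^1$ and holds as $t\to+\infty$, with no assumption on the size or the decay of the data. Negative energy forces at least one soliton to emerge. The proof rests on a Liouville theorem which requires neither symmetry nor closeness to a soliton: a non dispersive solution moving to the right is a soliton.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem and known results}

We study the Zakharov--Kuznetsov equation
\begin{equation}\tag{ZK}
\partial_tu+\partial_{1}(\Delta u+u^2)=0,\qquad (t,x)\in\RR\times\RR^d,\quad d\in\{2,3\},
\end{equation}
where $\partial_1=\partial_{x_1}$. It was derived in dimension three for ion-acoustic waves in a magnetized plasma \cite{ZK}. Unlike the KdV equation, it is not completely integrable.

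The Cauchy problem is globally well-posed in $H^1(\RR^d)$, by contraction in Bourgain spaces $X^{1,b}$ with $b>\frac12$ (Kinoshita \cite{Ki} for $d=2$, Herr and Kinoshita \cite{HK} for $d=3$). By a solution we always mean one given by this theory. Solutions are limits of smooth solutions, are bounded in $H^1$, and conserve
\[
M(u)=\int u^2,\qquad E(u)=\int\tfrac12|\nabla u|^2-\tfrac13u^3 .
\]
The equation is invariant under $(t,x_1)\mapsto(-t,-x_1)$.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^2=0$. Every positive $H^1$ solution is a translate of $Q$ \cite{GNN,Kw}. With $Q_c=cQ(\sqrt c\,\cdot)$, the \emph{solitons} are the solutions $Q_c(x-cte_1-x_0)$, $c>0$. By \cite{We83,Kw},
\begin{equation}\label{var}
M(f)=M(Q_c)\ \Longrightarrow\ E(f)\ge E(Q_c),\quad\text{with equality only for translates of }Q_c .
\end{equation}
For $d=3$, scaling and the Pohozaev identities give
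\begin{equation}\label{poho}
M(Q_c)=\sqrt c\,M(Q),\qquad E(Q_c)=-\tfrac c6M(Q_c),\qquad \|\partial_1Q\|_{L^2}^2=\tfrac13M(Q).
\end{equation}

For the generalized KdV equations, Martel and Merle \cite{MM0,MM1} showed that a non dispersive solution which stays close to a soliton is a soliton. Friederich \cite{Fr} obtained the corresponding statement near multi-solitons. He removed the closeness assumption in the two integrable cases, by inverse scattering, and asked whether such rigidity holds for other models, in particular for (ZK).

For (ZK), the Liouville property near a soliton and asymptotic stability are due to C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} for $d=2$ and to Farah, Holmer, Roudenko and Yang \cite{FHRY} for $d=3$. Both proofs use a spectral fact checked numerically. Multi-solitons were constructed by Valet \cite{Va}, and their asymptotic stability was proved by Pilod and Valet \cite{PV}. For large data, local decay is known along sequences of times in regions without solitons \cite{MMPP}, and breathers of a special algebraic form have been excluded \cite{FFMP}.

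The soliton resolution conjecture predicts that every solution splits into solitons and radiation. For the three-dimensional (ZK) equation it is supported by the simulations of Klein, Roudenko and Stoilov \cite{KRS}. The known proofs for equations of KdV type, such as \cite{ES,GGM}, use integrability. The model results for non-integrable equations concern radial wave equations \cite{DKM}.

\subsection{Main results}

A function on $\RR^3$ is \emph{cylindrical} if it depends only on $x_1$ and $x_2^2+x_3^2$. The flow preserves this symmetry.

\begin{theorem}[Soliton resolution]\label{main}
Let $u_0\in H^1(\RR^3)$ be cylindrical and let $u$ be the corresponding solution of (ZK). There exist speeds $c_1\ge c_2\ge\dots>0$, either finite in number (possibly none) or tending to $0$, and real functions $z_j$ with
\[
z_j(t)/t\to c_j,\qquad |z_i(t)-z_j(t)|\to\infty\quad(i\neq j)\qquad\text{as }t\to+\infty,
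\]
such that, for every $\beta>0$ different from all the $c_j$,
\begin{equation}\label{resol}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{c_j>\beta}Q_{c_j}(\cdot-z_j(t)e_1)\Big\|_{H^1(x_1>\beta t)}=0 .
\end{equation}
Moreover
\begin{equation}\label{trace}
\sum_jM(Q_{c_j})\le M(u_0),\qquad \sum_jE(Q_{c_j})\le E(u_0).
\end{equation}
\end{theorem}

By \eqref{poho} and \eqref{trace}, if $E(u_0)<0$ then at least one soliton emerges, and $c_1\ge6|E(u_0)|/M(u_0)$. Another immediate consequence is a large data answer, in this symmetry class, to the question raised in \cite{Fr}.

\begin{Cor}
Assume in addition that $\int_{x_1<\beta t}u^2(t)\to0$ as $t\to+\infty$, for some $\beta>0$. Then there are finitely many $c_j$, and $u(t)-\sum_jQ_{c_j}(\cdot-z_j(t)e_1)\to0$ in $L^2(\RR^3)$.
\end{Cor}

The main ingredient of Theorem \ref{main} needs no symmetry.

\begin{theorem}[Liouville property for large solutions]\label{liouville}
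Let $d\in\{2,3\}$ and let $U\not\equiv0$ be a solution of (ZK). Assume that there are $X:\RR\to\RR^d$ and $c_0,C>0$ such that
\begin{gather}
\forall\,\varepsilon>0,\ \exists\,R>0,\ \forall\,t\in\RR,\qquad\int_{|x-X(t)|>R}U^2(t,x)\,dx\le\varepsilon,\label{tight}\\
\forall\,s\le t,\qquad X_1(t)-X_1(s)\ge c_0(t-s)-C.\label{right}
\end{gather}
Then $U$ is a soliton.
\end{theorem}

\begin{Rq}
In particular (ZK) has no breather moving to the right. The analogous statement fails for the one-dimensional modified KdV equation, so the transverse variables have to play a role.
\end{Rq}

\subsection{Comments}

Theorem \ref{liouville} begins with smoothness and exponential decay, in the spirit of \cite{MM0,LM,Fr}. We then decompose the solution in time frequencies. At every nonzero frequency, the absence of radiation can be continued analytically along the complex characteristic variety, and this cancels the evanescent waves too. The time derivative of the solution therefore decays faster than any exponential, and so vanishes. Kuchment and Vainberg \cite{KV} used the connectedness of such a variety to exclude embedded eigenvalues of linear operators. The oblique coordinates we use are those of Gr\"unrock and Herr \cite{GH}.

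To pass to Theorem \ref{main}, we must rule out that radiation refocuses and creates solitons again and again. We show that $E+\frac\sigma6M$, measured to the right of the plane $x_1=\sigma t$, is asymptotically non-increasing. This comes from the fact that in dimension three every recurrent localized structure travels at the mean speed $-6E/M$, as solitons do. The idea of comparing the motions of mass and energy is taken from Tao \cite{Ta}. Solitons with equal speeds require a separate argument. No numerical computation is used.

Two questions remain open. We say nothing about the region $x_1<\beta t$, which contains the radiation. We also do not know how to remove the symmetry, whose main role is to keep all concentration on the axis in Proposition \ref{flux}.

Section \ref{sec2} proves Theorem \ref{liouville}. Sections \ref{sec3} and \ref{sec4} describe the motion of mass and energy at large scales. Theorem \ref{main} is proved in Section \ref{sec5}, except for a proposition on equal speeds which is proved in the Appendix.

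\section{Exponential decay and proof of Theorem \ref{liouville}}\label{sec2}

We write the proofs for $d=3$; for $d=2$, delete $x_3$ and its dual variable. For $c>0$ let $A=\partial_1(c-\Delta)$. On the transform $\int e^{\zeta\cdot x}f\,dx$, the operator $A$ acts as multiplication by $-q(\zeta)$, where $q(\zeta)=\zeta_1(c-\zeta\cdot\zeta)$. Let
\[
\cC=\{\alpha\in\RR^d:\ |\alpha|<2\alpha_1,\ |\alpha|<\sqrt c\},
\]
and let $\cK$ be the convex hull of $\cC\cup(-\cC)$, an open neighborhood of $0$. For $\alpha\in\cC$ there is $\gamma_\alpha>0$ such that, for all $\xi\in\RR^d$,
\begin{equation}\label{req}
\re q(\alpha+i\xi)=\alpha_1(c-|\alpha|^2+|\xi|^2)+2\xi_1\,\alpha\cdot\xi\ge\gamma_\alpha(1+|\xi|^2).
\end{equation}

\subsection{A linear rigidity property}

\begin{proposition}\label{linear}
Let $(\Theta,\nu)$ be a $\sigma$-finite measure space and set $\tn{f}^2=\int\|f_\theta\|_{L^2}^2\,d\nu$. Let $\omega_\theta\in\RR\setminus\{0\}$, $v_\theta$, $h_\theta$ be measurable families such that
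\begin{equation}\label{eqv}
(i\omega_\theta-A)v_\theta=-\partial_1h_\theta .
\end{equation}
Assume that
\begin{enumerate}
\item[(a)] $\tn{e^{\alpha\cdot x}\partial^\gamma v}+\tn{e^{2\alpha\cdot x}\partial^\gamma h}<\infty$ for all $\alpha\in\cK$ and all multi-indices $\gamma$;
\item[(b)] for some $C,\delta>0$, $\tn{wh}\le C\tn{we^{-\delta|x|}v}$ for every weight $w(x)\ge0$.
\end{enumerate}
Then $v=0$.
\end{proposition}

For $K\ge c/4$ and $\tau\in\RR$, the roots of $a^3-Ka+i\tau$ are
\begin{equation}\label{roots}
a_0=i\kappa,\qquad a_\pm=-\tfrac{i\kappa}2\pm m,\qquad\text{where }\kappa\in\RR,\quad\kappa^3+K\kappa=\tau,\quad m=\sqrt{K+\tfrac34\kappa^2}.
\end{equation}

\begin{Lem}\label{ode}
Let $B>0$, $l\in\{0,1\}$ and $(1+e^{Bs})F\in L^1(\RR)$. Let $f\in L^2(\RR)$ solve $\prod_j(-\partial_s-a_j)f=(-\partial_s)^lF$. If $m<B$, assume that $\int e^{a_+s}F\,ds=0$. Then
\[
\|\langle s\rangle^{-1}e^{Bs}f\|_{L^2}\le C\|\langle s\rangle e^{Bs}F\|_{L^2},
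\]
where $C$ depends only on $c$. If $l=1$, then $C$ may be replaced by $C/B$.
\end{Lem}

\begin{proof}
We have $a^l/\prod_j(a-a_j)=\sum_j\gamma_j/(a-a_j)$ with $|\gamma_j|\le2m^{l-2}$. Set
\[
f_j(s)=\int_s^\infty e^{a_j(s'-s)}F(s')\,ds'\quad(j=0,-),\qquad f_+(s)=-\int_{-\infty}^se^{a_+(s'-s)}F(s')\,ds' .
\]
Then $\sum\gamma_jf_j$ is a bounded solution which tends to $0$ at $+\infty$. Tempered solutions of the homogeneous equation are multiples of $e^{-i\kappa s}$, so $f=\sum\gamma_jf_j$. If $m<B$, then $f_+$ is also given by the first formula. In all cases
\[
e^{Bs}|f_j(s)|\le\int e^{-|B-\re a_j||s-s'|}e^{Bs'}|F(s')|\,ds' .
\]
Bounding the kernel by $1$ gives the inequality with constant $Cm^{l-2}$. If $m<B/2$, the kernel has $L^1$ norm at most $4/B$, which gives the constant $Cm^{l-2}/B$. Since $m\ge\sqrt c/2$, both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
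Let $X=x_1+\sqrt3x_2$ and $Y=x_1-\sqrt3x_2$.

\step{1}{Cancellation of the evanescent waves}
Fix $\theta$ outside a null set and write $\omega=\omega_\theta$. Let $V(a,b,\xi)$ and $G(a,b,\xi)$ be the integrals of $v_\theta$ and $-\partial_1h_\theta$ against $e^{aX+bY+i\xi x_3}$. The set $\cK$ contains $(a+b,\sqrt3(a-b),0)$ for real $a,b$ with $|a|+|b|<\sqrt c/2$. Hence $G$ is holomorphic near each point with $|\re a|+|\re b|<\sqrt c$ and $\xi$ real. Near the points with $\re a=\re b=0$ and $\xi$ real, $V$ is holomorphic too, and \eqref{eqv} reads
\begin{equation}\label{sep}
\big(i\omega+P_\xi(a)+P_\xi(b)\big)V=G,\qquad P_\xi(s)=(c+\xi^2)s-4s^3 .
\end{equation}
For $b=i\eta$ with $\eta,\xi$ real, the roots in $a$ of the first factor have the form \eqref{roots} with $K=(c+\xi^2)/4$. The map $(\eta,\xi)\mapsto(\kappa,\xi)$ is a real-analytic diffeomorphism of $\RR^2$. We claim that
\begin{equation}\label{cancel}
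e^{BX}\partial_1h_\theta\in L^2\quad\Longrightarrow\quad G(a_+,i\eta,\xi)=0\ \text{ whenever }m<B .
\end{equation}
By convexity of the set of admissible weights, $G(a_+,i\eta,\xi)$ is real-analytic on $\{m<B\}$. In the variables $(\kappa,\xi)$ this set is empty or is the interior of an ellipse. So it suffices to consider $(\kappa,\xi)$ near $0$. At $\kappa=\xi=0$ we have $a_+=\sqrt c/2$ and $\eta=\eta_0$, where $P_0(i\eta_0)=-i\omega$.

Let $r=\sqrt{c/12}$. For $a\in[0,\sqrt c/2]$ we have $0\le P_0(a)\le P_0(r)$. We solve $P_0(b)=-i\omega-P_0(a)$ along this segment, starting from $b=i\eta_0$ at $a=0$. In the strip $|\re b|<r$, the derivative $P_0'$ does not vanish. Moreover
\[
\re P_0(b)=\re b\,\big(c-4(\re b)^2+12(\operatorname{Im}b)^2\big).
\]
On the boundary of the strip, $|\re P_0(b)|\le P_0(r)$ thus forces $b$, hence $P_0(b)$, to be real. As $\omega\ne0$, the root never reaches the boundary and can be continued along the whole segment. At $a=\sqrt c/2$ we have $\re P_0(b)=0$, so $\re b=0$ and $b=i\eta_0$ again.

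By the implicit function theorem, this root extends to a holomorphic solution $b(a,\xi)$ of $i\omega+P_\xi(a)+P_\xi(b)=0$ near $[0,\sqrt c/2]\times\{0\}$. Since $\sqrt c/2+r<\sqrt c$, the function $G(a,b(a,\xi),\xi)$ is holomorphic there. It vanishes near $(0,0)$ by \eqref{sep}, hence also near $(\sqrt c/2,0)$. This proves \eqref{cancel}.

\step{2}{Superexponential decay}
Let $B^*>0$ be the supremum of the $B$ such that $\tn{e^{BX}v}<\infty$, and suppose that it is finite. By (b), $\tn{e^{BX}h}<\infty$ for $0\le B<B^*+\delta/2$. Interpolating with the unweighted bounds on all derivatives in (a), we get the same for $\partial_1h$. Take the Fourier transform of \eqref{eqv} in $(Y,x_3)$. By \eqref{cancel}, Lemma \ref{ode} with $l=0$, and Plancherel's theorem,
\[
\tn{\langle X\rangle^{-1}e^{BX}v}\le C\tn{\langle X\rangle e^{BX}\partial_1h}<\infty\qquad(0<B<B^*+\delta/2).
\]
This is a contradiction, so $B^*=\infty$. The same holds with $Y$ in place of $X$. As $x_1=(X+Y)/2$, we obtain $\tn{e^{Bx_1}v}<\infty$ for all $B\ge0$.

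\step{3}{Unique continuation}
Take now the Fourier transform of \eqref{eqv} in $(x_2,x_3)$, with dual variable $\eta$. We get the equation of Lemma \ref{ode} with $l=1$, $K=c+|\eta|^2$ and $F=-\hat h_\theta$. By Step 2 we may integrate it against $e^{a_+x_1}$, which gives $\int e^{a_+x_1}F=0$. By Lemma \ref{ode} and (b),
\[
\tn{\langle x_1\rangle^{-1}e^{Bx_1}v}\le\frac CB\tn{\langle x_1\rangle e^{Bx_1}h}\le\frac{C'}B\tn{\langle x_1\rangle^{-1}e^{Bx_1}v}<\infty .
\]
Taking $B$ large gives $v=0$.
\end{proof}

\begin{Cor}\label{noeig}
Let $L_0=-\Delta+1-2Q$ and $\omega\in\RR\setminus\{0\}$. If $v\in H^1$ solves $\partial_1L_0v=i\omega v$, then $v=0$.
\end{Cor}

\begin{proof}
This is \eqref{eqv} with $c=1$ and $h=2Qv$. If $v\in H^s$, then $e^{\alpha\cdot x}h\in H^s$ for $|\alpha|<1$. By \eqref{req}, for $\alpha\in\cC$ the equation $(i\omega-A)\tilde v=-\partial_1h$ has a unique solution in $e^{-\alpha\cdot x}L^2$, and it lies in $e^{-\alpha\cdot x}H^{s+1}$. By Cauchy's theorem, $\tilde v$ does not depend on $\alpha$. Lemma \ref{ode} in the variable $x_1$, where $m\ge1$, gives $e^{x_1/2}v\in L^2$. So $v=\tilde v$. By symmetry and convexity, $e^{\alpha\cdot x}v\in H^{s+1}$ for all $\alpha\in\cK$. Induction on $s$ gives (a), and Proposition \ref{linear} applies with $\Theta$ a point.
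\end{proof}

\subsection{Proof of Theorem \ref{liouville}}

For smooth $\varphi(t,x)$, bounded together with its derivatives,
\begin{equation}\label{massid}
\frac d{dt}\int\varphi U^2=\int(\varphi_t+\partial_1\Delta\varphi)U^2-\partial_1\varphi\,\big(|\nabla U|^2-\tfrac43U^3\big)-2\,\partial_1U\,\nabla\varphi\cdot\nabla U .
\end{equation}
With cut-off functions at a scale large compared with $|t-s|$, this gives $|X(t)-X(s)|\le C(1+|t-s|)$.

\step{1}{Exponential decay}
Let $n=e_1\pm\delta_0e_j$ with $j\ge2$ and $\delta_0$ small. Then $n\cdot(X(t)-X(s))\ge\frac34c_0(t-s)-C$ for $s\le t$. Let $\psi(r)=(1+e^{-\delta r})^{-1}$ with $\delta$ small. For fixed $t$ and $r>0$, set
\[
\varphi(s,x)=\psi\big(n\cdot(x-X(t))-r+\tfrac{c_0}2(t-s)\big).
\]
Since $|\psi'''|\le\delta^2\psi'$, \eqref{massid} gives
\[
\frac d{ds}\int\varphi U^2\le\int\psi'\,\big(-\tfrac12|\nabla U|^2-\tfrac{c_0}4U^2+\tfrac43|U|^3\big).
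\]
On a unit cube, $\int|U|^3\le C\|U\|_{L^2}\|U\|_{H^1}^2$. By \eqref{tight}, the cubic term is absorbed on the cubes far enough from $X(s)$. On the remaining cubes, $\psi'\le Ce^{-\delta(r+c_0(t-s)/4)}$. Also $\int\varphi U^2\to0$ as $s\to-\infty$, by \eqref{tight}. Integrating on $(-\infty,t]$, we find
\[
\int_{n\cdot(x-X(t))>r}U^2(t)\le Ce^{-\delta r}.
\]
The symmetry $(t,x)\mapsto(-t,-x)$ gives the same bound for $-n$. So $e^{\delta'|x-X(t)|}U(t)$ is bounded in $L^2$ for some $\delta'>0$.

\step{2}{The speed is constant}
By Step 1 and the equation, $\ell=\int U$ is conserved and $\frac d{dt}\int xU=M(U)e_1$. Also $\int xU=\ell X(t)+O(1)$. Hence $\ell\neq0$ and $X(t)=cte_1+O(1)$ with $c=M(U)/\ell$. By \eqref{right}, $c>0$. The function $W(t,x)=U(t,x+cte_1)$ solves $W_t=AW-\partial_1(W^2)$.

\step{3}{Smoothness and improved decay}
By Step 1 and \eqref{req},
\[
W(t)=-\int_{-\infty}^te^{(t-s)A}\partial_1(W^2)(s)\,ds
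\]
in $e^{-\alpha\cdot x}L^2$, for small $\alpha\in\cC$. By \eqref{req} again, this formula gives
\begin{equation}\label{gain}
\sup_t\|e^{\alpha\cdot x}W\|_{H^{r'}}\le C\sup_t\|e^{\alpha\cdot x}W^2\|_{H^r}\qquad(r'<r+1)
\end{equation}
for every $\alpha\in\cC$ for which the right side is finite. By symmetry, \eqref{gain} also holds on $-\cC$.

Let $D_s$ be the convex set of the $\alpha$ such that $e^{\alpha\cdot x}W\in L^\infty_tH^s$. By interpolation, $D_{9/10}$ is a neighborhood of $0$. The square of an $H^s$ function is in $H^{\min(s,2s-3/2)}$ if $s>\frac34$ and $s\ne\frac32$. So \eqref{gain} shows, step by step, that every $D_s$ is a neighborhood of $0$. For $s\ge2$ it also shows that $\alpha\in\pm\cC$ and $\alpha/2\in D_s$ imply $\alpha\in D_s$. Hence $\cK\subset D_s$ for all $s$.

\step{4}{Conclusion}
The closure $\Omega$ of $\{W(t):t\in\RR\}$ in $H^1$ is compact and invariant, and its elements satisfy the bounds of Step 3. Let $\mu$ be an invariant probability measure on $\Omega$. For $f\in\Omega$ set $v(f)=Af-\partial_1(f^2)$ and $h(f)=2fv(f)$.

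Let $\mathcal D$ be the skew-adjoint generator of the flow on $L^2(\mu)$. Viewing $f,v,h$ as functions of $x$ with values in $L^2(\mu)$, we have $\mathcal Df=v$ and $\mathcal Dv=Av-\partial_1h$. By the spectral theorem, $L^2(\mu)$ is unitarily equivalent to a space $L^2(\Theta,\nu)$ on which $\mathcal D$ is multiplication by $i\omega_\theta$. The images $v_\theta,h_\theta$ satisfy \eqref{eqv}. Moreover $v_\theta=i\omega_\theta f_\theta$ vanishes where $\omega_\theta=0$. For every weight $w$ we have $\tn{wv}^2=\int\|wv(f)\|_{L^2}^2\,d\mu$, and likewise for $h$ and for derivatives. So Step 3 gives (a) and (b), and Proposition \ref{linear} yields $v=0$ $\mu$-almost everywhere.

Thus $\Omega$ contains some $f$ with $\Delta f-cf+f^2=0$, $M(f)=M(U)>0$ and $E(f)=E(U)$. As $f=(c-\Delta)^{-1}f^2>0$, it is a translate of $Q_c$. By \eqref{var}, so is $U(0)$. \qed

\section{Fluxes of mass and energy at large scales}\label{sec3}

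From now on $d=3$, $x=(z,y)\in\RR\times\RR^2$, and all functions are cylindrical. Fix $K>0$ and let $\cS$ be the set of solutions with $\sup_t\|u(t)\|_{H^1}\le K$. Constants may depend on $K$.

By symmetry, the $H^1$ norm of $u(t)$ on a unit cube tends to $0$, uniformly, as the cube moves away from the axis. Hence cylindrical $H^1$ functions embed compactly in $L^r(|z|<R)$ for $2<r<6$. We give $\cS$ the topology of weak convergence of $u(0)$ in $H^1$, for which it is compact and metrizable. If $u_n\to u$ in $\cS$, then $u_n(t)\rightharpoonup u(t)$, and $u_n\to u$ in $L^r(|z|<R)$ locally uniformly in time. Indeed, $u_n$ is bounded in $X^{1,b}$ on short intervals, so every limit point is the unique solution in that space. Translations in $(t,z)$ act continuously on $\cS$.

Define the densities
\begin{align*}
\rho&=u^2,& j&=-|\nabla u|^2-2u_z^2+\tfrac43u^3,\\
e&=\tfrac12|\nabla u|^2-\tfrac13u^3,& k&=-|\nabla u_z|^2-\tfrac12|\nabla^2u|^2-u^2(u_{zz}+\Delta u)-\tfrac12u^4 .
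\end{align*}
For $\varphi=\varphi(t,z)$ with $\varphi_z$ compactly supported in $z$, integration by parts gives
\begin{equation}\label{cons}
\frac d{dt}\int\varphi\rho=\int\varphi_t\rho+\varphi_zj+\varphi_{zzz}\rho,\qquad
\frac d{dt}\int\varphi e=\int\varphi_te+\varphi_zk+\varphi_{zz}r,
\end{equation}
where $|r|\le C|\nabla u|(|\nabla^2u|+u^2)$. These identities extend to $H^1$ solutions, because the $X^{1,b}$ norm controls $\nabla^2u$ in $L^\infty_zL^2_{t,y}$ by Kato smoothing \cite{RV}.

Note that $k\le-\frac14|\nabla^2u|^2+Cu^4$. A nonnegative $g\in C_c^\infty(\RR)$ satisfies $g'^2\le C_gg$. So, for a non-decreasing $\varphi$ varying at scale $R\ge1$, the term $\varphi_{zz}r$ is bounded by $\frac18\varphi_z(|\nabla^2u|^2+u^4)+CR^{-3}|\nabla u|^2$. In particular
\begin{equation}\label{kato}
\frac1R\int_{|t-t_0|<R}\int_{|z-z_0|<R}|\nabla^2u|^2\le C\qquad(u\in\cS,\ R\ge1).
\end{equation}
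Together with the compact embedding, this shows that for $0\le\varphi\in C_c(\RR^2)$,
\begin{equation}\label{lsc}
\iint\varphi\rho,\quad\iint\varphi e,\quad-\iint\varphi j,\quad-\iint\varphi k\quad\text{are lower semicontinuous on }\cS .
\end{equation}

\begin{Lem}\label{small}
For each $\eta>0$ there is $\varepsilon>0$ with the following property. If $\|f\|_{H^1}\le K$, $\varphi=\varphi(z)\ge0$, and the mass of $f$ within distance $1$ of $\operatorname{supp}\varphi$ is at most $\varepsilon$, then
\[
\int\varphi\,(|f|^3+f^4)\le\eta\int\varphi\,(f^2+|\nabla f|^2)+C\|(\sqrt\varphi)'\|_{L^\infty}^2 .
\]
\end{Lem}

\begin{proof}
On each unit cube, use the Gagliardo--Nirenberg inequality and $\sup\varphi\le2\inf\varphi+2\|(\sqrt\varphi)'\|^2_{L^\infty}$.
\end{proof}

Let $u_n\in\cS$ and $R_n\to\infty$. For each density $g\in\{\rho,e,j,k\}$ of $u_n$, the functions $(\tau,\zeta)\mapsto R_n\int g(R_n\tau,R_n\zeta,y)\,dy$ are bounded in $L^1_{\rm loc}(\RR^2)$, by \eqref{kato}. Along a subsequence they converge to Radon measures, still denoted by $\rho,e,j,k$. We call these a \emph{macroscopic limit} of $(u_n,R_n)$. By \eqref{cons},
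\[
\partial_\tau\rho+\partial_\zeta j=0,\qquad\partial_\tau e+\partial_\zeta k=0 .
\]
The functions $\tau\mapsto\int\chi(z/R_n)u_n^2(R_n\tau)$ are uniformly Lipschitz for $\chi\in C_c^\infty$, so the mass also converges for each fixed $\tau$.

\begin{proposition}\label{flux}
Every macroscopic limit satisfies, for all constants $\sigma,\kappa\ge0$,
\begin{equation}\label{fluxineq}
k-\sigma e+\kappa(j-\sigma\rho)\le\tfrac1{24}(\sigma-6\kappa)^2\rho .
\end{equation}
\end{proposition}

\begin{proof}
Let $f$ be the density given by the left side minus the right side, and let $p=u^2+|\nabla u|^2+|\nabla^2u|^2$. For a density $g$ of $U\in\cS$, write
\[
\langle g\rangle(U)=\int_0^1\!\!\int_{0<z<1}g\,dx\,dt,\qquad[g](U)=\int_0^1\!\!\int_{\RR^3}g\,dx\,dt .
\]

\step{1}{An invariant measure}
Fix $0\le\varphi\in C_c^\infty(\RR^2)$ and define measures on $\cS$ by
\[
P_n=\frac1{R_n}\iint\varphi\Big(\frac t{R_n},\frac z{R_n}\Big)\,\delta_{u_n(t+\cdot,\,z+\cdot)}\,dt\,dz .
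\]
We must show that $\limsup\int\langle f\rangle\,dP_n\le0$. By \eqref{kato}, $\int\langle p\rangle\,dP_n\le C$, and the same holds for each fixed translate of $\langle p\rangle$. Near any $U\ne0$, some translate of $\langle\rho\rangle$ is bounded below. So the $P_n$ are uniformly finite on compact subsets of $\cS\setminus\{0\}$, and a subsequence converges vaguely there to a measure $P$. This measure is invariant under translations in $(t,z)$, and $\int\langle p\rangle\,dP\le C$.

The quadratic part of $f$ is nonpositive, so $\langle f\rangle$ is upper semicontinuous. Also $|\langle f\rangle|\le C\langle p\rangle$. Finally $\langle f\rangle\le C\langle|u|^3+u^4\rangle\le o(1)\langle p\rangle$ as $U\to0$ in $\cS$, by the compact embedding. Hence
\[
\limsup\int\langle f\rangle\,dP_n\le\int\langle f\rangle\,dP .
\]

\step{2}{Mass transport}
Let $\mu=\langle\rho\rangle P$, a finite measure. Let $G\ge0$ be a Borel function on $\cS$, invariant under translations in $z$. Write $M$ as the sum of the integer translates of $\langle\rho\rangle$ in $z$, and use the invariance of $P$. This gives, for $g\ge0$,
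\begin{equation}\label{transport}
\int G\langle g\rangle\,dP=\int G\,\frac{[g]}M\,d\mu .
\end{equation}
In particular $[p]/M$ is $\mu$-integrable. Taking for $g$ a time translate of $\rho$, we also see that $\int G\,d\mu$ is unchanged when $G$ is composed with a time translation. Consequently, if $F$ is bounded on bounded sets of $H^1$ and invariant under translations in $z$, and if $h=h(M,E)$ is bounded, then
\begin{equation}\label{stat}
\int h\,\big(F(U(1))-F(U(0))\big)\,d\mu=0 .
\end{equation}

\step{3}{Two virial identities}
For $\mu$-almost every $U$ we have $U\in L^2(0,1;H^2)$, which justifies the computations below. Let $T=\partial_z(\partial_z^2-\delta^2)^{-1}$. Let $B=v\cdot\nabla_y+\frac12\operatorname{div}v$, where $v=y\chi(y/L)$ and $\chi$ is a cut-off equal to $1$ near $0$. These operators are skew-symmetric and commute. So $F=(TU,BU)_{L^2}$ satisfies
\[
\frac{dF}{dt}=-2\big(T\partial_z(\Delta U+U^2),BU\big)_{L^2}.
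\]
As $\delta\to0$, $T\partial_z$ tends strongly to the identity. Integrating by parts and then letting $L\to\infty$, the right side tends to
\[
2\int|\nabla_yU|^2-\tfrac23\int U^3=\int j+6E .
\]
Next take $F=\iint R\arctan\big(\frac{z-z'}R\big)\,e(x)\rho(x')\,dx\,dx'$. By \eqref{cons}, $dF/dt\to M\int k-E\int j$ as $R\to\infty$. By \eqref{stat} and dominated convergence,
\[
\int h\,([j]+6E)\,d\mu=0,\qquad\int h\,(M[k]-E[j])\,d\mu=0 .
\]
Let $\bar c=-6E/M$. Conditionally on $(M,E)$, the mean of $[j]$ is thus $\bar cM$ and that of $[k]$ is $\bar cE$. By \eqref{transport},
\[
\int\langle f\rangle\,dP=\int\Big(-\tfrac16(\bar c-\sigma)(\bar c-6\kappa)-\tfrac1{24}(\sigma-6\kappa)^2\Big)d\mu\le0.\qedhere
\]
\end{proof}

Set $D_\sigma=-k+\sigma e-\frac\sigma6(j-\sigma\rho)$.

\begin{Cor}\label{dissip}
Let $\sigma>0$ be a continuous function on an open subset of $\RR^2$. In a macroscopic limit, $D_\sigma\ge0$ on this set. If $D_\sigma=0$ there, then $j=\sigma\rho$ and $e=-\frac\sigma6\rho$ there.
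\end{Cor}

\begin{proof}
Take densities with respect to a measure dominating $\rho,e,j,k$. At almost every point, \eqref{fluxineq} holds for all values of the two parameters, in particular for $(\sigma,\sigma/6)$. If there is equality at this value, the derivatives with respect to both parameters vanish.
\end{proof}

\section{Convergence of the distribution of speeds}\label{sec4}

For $u\in\cS$ and $t>0$, let $\nu[u,t]$ be the image of $u^2(t)\,dx$ under $x\mapsto z/t$, and let
\[
\Lambda[u,t](\sigma)=\int_{z>\sigma t}\big(e+\tfrac\sigma6\rho\big)(t)\,dx,\qquad\sigma>0 .
\]
These functions are bounded by $C(1+\sigma)$. For $t_n\to\infty$, we write $(u_n,t_n)\to\Lambda$ if $\Lambda[u_n,t_n]\to\Lambda$ in $\mathcal D'(0,\infty)$. We call the sequence \emph{stationary} if $(u_n,\lambda t_n)\to\Lambda$ for every $\lambda>0$. Subsequences will be extracted without mention.

For $0\le g\in C_c^\infty(0,\infty)$, \eqref{cons} gives
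\begin{equation}\label{dW}
\frac d{dt}\langle\Lambda[u,t],g\rangle=-\frac1t\int g(\tfrac zt)D_{z/t}\,dx+\frac1{t^2}\int g'(\tfrac zt)\,r\,dx+O(t^{-3}).
\end{equation}
The right side is at most $C/t$. By Lemma \ref{small}, there is $\varepsilon>0$ such that, for large $t$,
\begin{equation}\label{exact}
\frac d{dt}\langle\Lambda[u,t],g\rangle\le Ct^{-3}\quad\text{if $\nu[u,t]$ gives mass at most $\varepsilon$ to a fixed neighborhood of $\operatorname{supp}g$.}
\end{equation}

\begin{Lem}\label{states}
Let $u_n\in\cS$, $t_n\to\infty$ and $(u_n,t_n)\to\Lambda$.
\begin{enumerate}
\item[(i)] If $t_n\le t_n'\le Ct_n$ and $(u_n,t_n')\to\Lambda'$, then $\Lambda'\le\Lambda$.
\item[(ii)] If the limits of $(u_n,t_n/2)$ and $(u_n,2t_n)$ agree on an open interval $I\subset(0,\infty)$, then $\nu[u_n,t_n]\to-6\,\partial_\sigma^2\Lambda$ on $I$. This measure is purely atomic, and its atoms in $[\sigma_0,\infty)$ have mass at least $\varepsilon(\sigma_0)>0$.
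\item[(iii)] If $L_n\to\infty$, there are stationary sequences $(u_n,t_n^\pm)$ with $t_n/L_n\le t_n^-\le t_n\le t_n^+\le L_nt_n$, whose limits satisfy $\Lambda^+\le\Lambda\le\Lambda^-$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take a macroscopic limit of $(u_n,t_n)$ and let $\sigma=\zeta/\tau$. Integrate \eqref{dW}, using the bound $C/t$ near the endpoints. Since $D_\sigma\ge0$, we get (i).

In case (ii), the same computation gives $D_\sigma=0$ on $\{\frac12<\tau<2,\ \sigma\in I\}$. So $j=\sigma\rho$ and $e=-\sigma\rho/6$ there. By the first identity, the limit $\nu$ of $\nu[u_n,\tau t_n]$ on $I$ does not depend on $\tau$. By (i), the same is true of the limit of $(u_n,\tau t_n)$. For $\chi\in C_c^\infty(I)$,
\[
\langle\Lambda[u,t],\chi''\rangle=\int\chi'(\tfrac zt)\big(e+\tfrac z{6t}\rho\big)-\tfrac16\int\chi(\tfrac zt)\rho .
\]
Averaging over $t=\tau t_n$ gives $\partial^2_\sigma\Lambda=-\nu/6$. If an open interval in $I\cap(\sigma_0/2,\infty)$ has small enough $\nu$-measure, Lemma \ref{small} gives $j\le\frac\sigma2\rho$ above it, so its measure is zero. This proves (ii).

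By (i), the limits of $(u_n,2^lt_n)$ are monotone in $l\in\mathbb Z$, so they converge as $l\to\pm\infty$. To get (iii), take $t_n^\pm=2^{\pm l_n}t_n$ with $l_n\to\infty$ slowly.
\end{proof}

Part (i) does not prevent errors from accumulating over many dyadic intervals. The next result does.

\begin{proposition}\label{noreturn}
Let $u_n\in\cS$ and $T_n'\ge T_n\to\infty$. Assume that $(u_n,T_n)\to\Lambda^0$ and that $(u_n,T_n')$ is stationary with limit $\Lambda^1$. Then $\Lambda^1\le\Lambda^0$.
\end{proposition}

\begin{proof}
Let $\cE$ be the set of limits of stationary subsequences $(u_n,t_n)$ with $T_n\le t_n\le T_n'$. By Lemma \ref{states}(ii), its elements are concave and piecewise affine, and their jumps of slope are bounded below on compact sets. By a diagonal argument, $\cE$ is compact for locally uniform convergence. Every limit along times $t_n\in[T_n,2T_n']$ dominates an element of $\cE$. Indeed, it equals $\Lambda^1$ if $T_n'/t_n$ is bounded, and otherwise Lemma \ref{states}(iii) applies.

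The function $\lambda(\sigma)=\min_{\Lambda\in\cE}\Lambda(\sigma)$ is concave, and $\lambda\le\Lambda^0$. It suffices to show that $\Lambda^1(\beta)=\lambda(\beta)$ at each point $\beta$ where $\lambda$ is differentiable.

\step{1}{An empty interval}
Call $\Lambda\in\cE$ \emph{minimal} if $\Lambda(\beta)=\lambda(\beta)$. A minimal element is differentiable at $\beta$, with slope $\lambda'(\beta)$. By compactness and the lower bound on the jumps, there is $\delta>0$ such that each $\Lambda\in\cE$ with $\Lambda(\beta)\le\lambda(\beta)+\delta$ is affine on $I=(\beta-\delta,\beta+\delta)$. In particular all minimal elements coincide on $I$. Let $g\ge0$ be a smooth function of integral $1$, even about $\beta$, with small enough support. Then for $\Lambda\in\cE$,
\begin{equation}\label{minimal}
\langle\Lambda,g\rangle\le\lambda(\beta)\iff\Lambda\text{ is minimal}.
\end{equation}

\step{2}{The interval stays empty}
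Let $(u_n,t_n)$ be stationary with a minimal limit, where $t_n\in[T_n,T_n']$. Let $0\le\chi\in C_c^\infty(I)$ be equal to $1$ near $\operatorname{supp}g$, and let $m_n(t)=\int\chi\,d\nu[u_n,t]$. By Lemma \ref{states}(ii), $m_n(t_n)\to0$. Let $t_n'$ be the first time in $[t_n,T_n']$ at which $m_n=\varepsilon$, or $t_n'=T_n'$ if there is none. By \eqref{exact},
\begin{equation}\label{stay}
\langle\Lambda[u_n,t],g\rangle\le\lambda(\beta)+o(1)\qquad\text{for }t_n\le t\le t_n' .
\end{equation}

Suppose that $m_n(t_n')=\varepsilon$ along a subsequence. Let $\Lambda_-\ge\Lambda_+$ be the limits along $t_n'/2$ and $2t_n'$. We know that $\Lambda_+$ dominates some $\Lambda_+^*\in\cE$. Also $\Lambda_-\le\Lambda_-^*$ for some $\Lambda_-^*\in\cE$ obtained along times in $[t_n,t_n']$. This is clear if $t_n'/t_n$ is bounded, and otherwise follows from Lemma \ref{states}(iii). By \eqref{stay} and \eqref{minimal}, both $\Lambda_\pm^*$ are minimal. Hence $\Lambda_-$ and $\Lambda_+$ are equal and affine on $I$. Lemma \ref{states}(ii) then gives $m_n(t_n')\to0$, a contradiction.

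So $t_n'=T_n'$ for large $n$, and $\Lambda^1$ is minimal by \eqref{stay}.
\end{proof}

\begin{Cor}\label{clusters}
Let $u\in\cS$. There are speeds $\sigma_1>\sigma_2>\dots>0$, finite in number or tending to $0$, and masses $m_i>0$ such that, for $\sigma>0$ different from all $\sigma_i$, as $t\to+\infty$,
\begin{equation}\label{limME}
\int_{z>\sigma t}\rho\to\sum_{\sigma_i>\sigma}m_i,\qquad\int_{z>\sigma t}e\to-\sum_{\sigma_i>\sigma}\frac{\sigma_im_i}6 .
\end{equation}
If $I\subset(0,\infty)$ is a closed interval, bounded or not, which contains no $\sigma_i$, then $\|u(t)\|_{H^1(z/t\in I)}\to0$. Finally, $-\frac16\sum_i\sigma_im_i\le E(u)$.
\end{Cor}

\begin{proof}
By Proposition \ref{noreturn}, all stationary sequences $(u,t_n)$ have the same limit $\Lambda^\infty$. By Lemma \ref{states}(iii), $\Lambda[u,t]\to\Lambda^\infty$ as $t\to+\infty$. By Lemma \ref{states}(ii), $\nu[u,t]\to-6\,\partial_\sigma^2\Lambda^\infty=\sum m_i\delta_{\sigma_i}$ on $(0,\infty)$.

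Integrate \eqref{cons} on $[0,t]$ with a time-independent weight which increases from $0$ to $1$ on $[\sigma t/2,\sigma t]$. The weighted mass and energy at time $t$ are at most $o(1)+C/\sigma$. So $\limsup_{t}\|u(t)\|_{H^1(z>\sigma t)}\to0$ as $\sigma\to\infty$. This gives the first limit in \eqref{limME} and $\Lambda^\infty(\sigma)=-\frac16\sum m_i(\sigma_i-\sigma)_+$.

The second limit follows in $\mathcal D'(0,\infty)$. Differentiating it in $\sigma$, we see that the localized energy, like the localized mass, tends to $0$ away from the $\sigma_i$. This gives the $H^1$ statement, and then the second limit for each $\sigma$.

Finally apply Proposition \ref{noreturn} to $u_n(t,z,y)=u(t-n,z-n^2,y)$, with $T_n=n$ and $T_n'=n^3$. We get $\Lambda^\infty(\sigma)\le E(u)+\frac\sigma6M(u)$, and we let $\sigma\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

Choose $K$ so that $u\in\cS$. Fix one of the speeds $c=\sigma_i$ of Corollary \ref{clusters}, and set
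\[
m=m_i,\qquad s=e+\tfrac c6\rho,\qquad S=E+\tfrac c6M .
\]
There are $\eta_0>0$ and $\eta(t)\to0$, with $t\eta(t)\to\infty$, such that
\begin{equation}\label{empty}
\|u(t)\|_{H^1(t\eta(t)<|z-ct|<t\eta_0)}\to0 .
\end{equation}
This divides $u$ into three parts. The middle part has limiting mass $m$ and limiting energy $-cm/6$. Let $M_\pm,E_\pm$ be the limiting masses and energies of the right and left parts, and let $S_\pm=E_\pm+\frac c6M_\pm$. Then $S_++S_-=S(u)$.

\step{1}{Cutting the middle part}
Let $\psi$ increase from $0$ to $1$, with $\psi'\in C_c^\infty$. We claim that if $t_n,R_n\to\infty$, $R_n=o(t_n)$ and $z_n=ct_n+o(t_n)$, then
\begin{equation}\label{cut}
\int\psi\Big(\frac{z-z_n}{R_n}\Big)s(t_n)\,dx\to S_+ .
\end{equation}
Fix a small $\delta>0$. Set $T_n=R_n/\delta$, $g(\sigma)=\delta^{-1}\psi'((\sigma-c)/\delta)$ and
\[
u_n(t,z,y)=u(t+t_n-T_n,\,z+z_n-cT_n,\,y).
\]
The left side of \eqref{cut} equals $\langle\Lambda[u_n,T_n],g\rangle+O(\delta)$. Choose $T_n'$ such that $T_n'/t_n\to0$ slowly enough. By \eqref{empty}, $(u_n,T_n')$ is stationary with limit
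\[
E_++\tfrac\sigma6M_+-\tfrac m6(c-\sigma)_+ ,
\]
which equals $S_+$ at $\sigma=c$. Apply Proposition \ref{noreturn} and let $\delta\to0$. The lower limit in \eqref{cut} is thus at least $S_+$. The same argument for the solutions $u(t_n+T_n-t,\,z_n+cT_n-z,\,y)$ gives $\liminf\int(1-\psi)s\ge S_-$. Since $S$ is conserved, \eqref{cut} follows.

\step{2}{Limit solutions}
Let $\cH$ be the set of nonzero limits in $\cS$ of $u(t_n+\cdot,z_n+\cdot)$, where $t_n\to\infty$ and $z_n=ct_n+o(t_n)$. The set $\cH\cup\{0\}$ is closed and invariant under translations. We claim that for $U_n\in\cH$ and $R_n\to\infty$, every macroscopic limit of $(U_n,R_n)$ satisfies
\begin{equation}\label{rigid}
j=c\rho,\qquad e=-\tfrac c6\rho .
\end{equation}
For each $n$, choose a translate $u_n$ of $u$ far enough along the sequence which defines $U_n$. By \eqref{lsc}, we can arrange that a macroscopic limit of $(u_n,R_n)$ satisfies $\tilde\rho\ge\rho$, $\tilde e\ge e$, $\tilde j\le j$ and $\tilde k\le k$. Hence $\tilde D_c\ge D_c\ge0$. We can also arrange that \eqref{cut} applies at the scale $R_n$. Then $\int\psi((z-ct)/R_n)s(u_n(t))\,dx\to S_+$ for $t=\tau R_n$, for every $\tau$ and $\psi$. By \eqref{cons}, this means that $\tilde D_c=0$. So $D_c=0$, and Corollary \ref{dissip} gives \eqref{rigid}.

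Apply this to a constant sequence $U\in\cH$. The limiting mass is $M(U)\delta_0$ at $\tau=0$, and it is transported at speed $c$. Therefore
\begin{equation}\label{cone}
\forall\,\lambda>0,\qquad\int_{|z-ct|>\lambda|t|}U^2(t)\to0\quad\text{as }t\to\pm\infty .
\end{equation}
Let $\chi$ be a cut-off equal to $1$ near $[0,c]$. By \eqref{rigid}, smooth averages of $\int\chi(z/R_n)s(U(t))$ over $0<t<R_n$ tend to $0$. By \eqref{cone}, $\int(1-\chi(z/R_n))s(U(t))\ge-o(1)$ at these times. Hence $S(U)\ge0$.

\step{3}{Profile decomposition}
Let $f_n$ be bounded in $H^1$, with $S(f_n)\to0$. Assume that every nonzero weak limit of $z$-translates of $f_n$ is the initial value of an element of $\cH$. Apply the profile decomposition \cite{HmK}; by symmetry, only translations in $z$ occur. The functional $S$ decouples. It is nonnegative on the profiles, and it controls the $H^1$ norm of a remainder which is small in $L^3$. So $S$ vanishes on each profile, and the remainder is small in $H^1$.

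By \eqref{var} and \eqref{poho}, $S(f)=0$ and $f\ne0$ imply $M(f)\ge M(Q_c)$. So there are finitely many profiles, and along a subsequence
\begin{equation}\label{profiles}
f_n=\sum_{l=1}^JU^l(0,\cdot-z_n^le_1)+o_{H^1}(1),\qquad U^l\in\cH,\qquad|z_n^l-z_n^{l'}|\to\infty\quad(l\ne l').
\end{equation}
By \eqref{empty}, this applies to a smooth truncation of the middle part of $u(t_n)$, for any $t_n\to\infty$. Each element of $\cH$ occurs as a profile in this way, so $S=0$ on $\cH$. Hence \eqref{profiles} also applies to $f_n=U(s_n)$, for any $U\in\cH$ and $s_n\in\RR$.

\step{4}{Every element of $\cH$ is a soliton}
We need the following result, proved in the Appendix. For $N\ge2$ let
\[
d_N(f)=\inf_{z_1,\dots,z_N}\Big\{\Big\|f-\sum_{j=1}^NQ_c(\cdot-z_je_1)\Big\|_{H^1}+\sum_{j\ne l}\frac1{|z_j-z_l|}\Big\}.
\]

\begin{proposition}\label{equal}
For each $N\ge2$ there is $\alpha>0$ such that no cylindrical solution $U$ satisfies all of the following: $M(U)=NM(Q_c)$, $S(U)=0$, \eqref{cone}, and $d_N(U(t))\le\alpha$ for all $t\ge0$.
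\end{proposition}

Suppose that $\cH$ contains solutions which are not solitons. Let $m_*$ be the infimum of their masses, and choose one of them, $U$, with $M(U)<m_*+M(Q_c)$.

Assume first that $J=1$ in \eqref{profiles} for every sequence $U(s_n)$. Then \eqref{tight} holds with some $X(t)=X_1(t)e_1$. Apply \eqref{rigid} to translates of $U$. This gives $X_1(s+R)-X_1(s)=cR+o(R)$ as $R\to\infty$, uniformly in $s$, hence \eqref{right}. By Theorem \ref{liouville}, $U$ is a soliton, a contradiction.

So some sequence $U(s_n)$ has $J\ge2$ profiles. Whenever this happens, the profiles have mass less than $m_*$. They are therefore solitons, of speed $c$ because $S=0$. Thus $M(U)=NM(Q_c)$ with $N\ge2$, and $d_N(U(s_n))\to0$. We may assume that $s_n>0$, the other case being symmetric.

Let $0<\alpha<d_N(U(0))$, and let $t_n$ be the last time in $[0,s_n]$ at which $d_N(U(t_n))=\alpha$. The sequence $U(t_n)$ has a single profile, since otherwise $d_N(U(t_n))\to0$. So, up to translations, it converges in $H^1$ to $U_\alpha(0)$ for some $U_\alpha\in\cH$. By continuity of the flow, $s_n-t_n\to\infty$ and $d_N(U_\alpha(t))\le\alpha$ for all $t\ge0$. For small $\alpha$, this contradicts Proposition \ref{equal}.

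\step{5}{Conclusion}
By Steps 3 and 4, $m_i=N_iM(Q_{\sigma_i})$ for an integer $N_i$. Moreover every sequence $t_n\to\infty$ has a subsequence along which the middle part of $u(t_n)$ is, up to $o_{H^1}(1)$, a sum of $N_i$ translates of $Q_{\sigma_i}$ with diverging mutual distances. So this holds as $t\to+\infty$. Let $(c_j)$ list the $\sigma_i$, each repeated $N_i$ times. Corollary \ref{clusters} now gives \eqref{resol} and \eqref{trace}. \qed

\section{Appendix: Proof of Proposition \ref{equal}}

The idea is that the conservation laws force radiation to be present between the solitons, while a virial identity shows that it cannot stay there.

By scaling, $c=1$. Suppose that $U$ exists, and replace $z$ by $z-t$. Then $U_t=-w_z$, where $w=\Delta U-U+U^2$. Let $\mathcal W=E+\frac12M$. By \eqref{poho}, $\mathcal W(U)=N\mathcal W(Q)$ and $\mathcal W(Q)=\|\partial_zQ\|_{L^2}^2$. We write $(\cdot,\cdot)$ for the scalar product of $L^2$. In Steps 2 to 4, $o(\cdot)$ refers to $\alpha\to0$, and all constants are uniform in $t\ge0$ and in $U$.

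\step{1}{Tails}
By \eqref{cone}, for each $\lambda>0$ the mass outside $|z|\le\lambda|t|+C_\lambda$ is small at all times. Repeat Step 1 of the proof of Theorem \ref{liouville}, with $n=\pm e_1$ and this slab in place of the ball around $X$. The only change is a factor $e^{\delta\lambda|t|}$. Then repeat Step 3 of that proof with the weights $e^{\pm\delta z}$; the Duhamel integrals still converge. We obtain $\delta>0$ such that
\begin{equation}\label{tails}
\|e^{\pm\delta z}U(t)\|_{H^4}\le C_\lambda e^{\lambda|t|}\qquad\text{for every }\lambda>0 .
\end{equation}

\step{2}{Modulation}
By the implicit function theorem, for $t\ge0$ we can write
\[
U=R+\epsilon,\qquad R=\sum_jQ_j,\qquad Q_j=Q(\cdot-z_j(t)e_1),\qquad(\epsilon,\partial_zQ_j)=0,
\]
with $z_j\in C^1$, $\|\epsilon\|_{H^1}=o(1)$ and $|z_j-z_l|^{-1}=o(1)$. Set
\[
G=\sum_{j\ne l}Q_jQ_l,\qquad F=\sum_{j\ne l}\int Q_j^2Q_l,\qquad a_j=(\epsilon,Q_j),\qquad\cN^2=F+\sum_ja_j^2 .
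\]
Then $w=-L\epsilon+\epsilon^2+G$, where $L=-\Delta+1-2R$. Recall that $Q(x)=e^{-(1+o(1))|x|}$ at infinity and $|\nabla Q|\le CQ$. So $\|G\|_{L^2}$ and $(\partial_zQ_j,\partial_zQ_l)$, $j\neq l$, are $o(\sqrt F)$.

The equation for $Q$ gives $-CF\le\mathcal W(R)-N\mathcal W(Q)\le-\frac12F$. Expanding $\mathcal W(R+\epsilon)=N\mathcal W(Q)$, we deduce that, up to errors $o(F+\|\epsilon\|_{H^1}^2)$,
\begin{equation}\label{wein}
F\le(L\epsilon,\epsilon)\le CF .
\end{equation}
We use the standard coercivity estimate $\|\epsilon\|^2_{H^1}\le C(L\epsilon,\epsilon)+C\sum a_j^2$ (see \cite{We85,Kw}, and \cite{PV} for sums of solitons). It gives $\|\epsilon\|_{H^1}\le C\cN$.

Let $\dot Q=\partial_cQ_c|_{c=1}$, so that $L_0\dot Q=-Q$ and $(\dot Q,Q)=\frac14M(Q)$. Let $\dot Q_j$ be its translates, and write
\[
\epsilon=\sum_jb_j\dot Q_j+\epsilon^\perp,\qquad b_j=a_j/(\dot Q,Q).
\]
Then $(L\epsilon,\epsilon)=(L\epsilon^\perp,\epsilon^\perp)-(\dot Q,Q)\sum b_j^2+o(\cN^2)$. With \eqref{wein}, this gives
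\begin{equation}\label{rad}
\|\epsilon^\perp\|_{H^1}\ge\cN/C .
\end{equation}

We have $\epsilon_t=-w_z+\sum z_j'\partial_zQ_j$. Differentiating the orthogonality conditions, we find $|z_j'|\le C\cN$ and
\begin{equation}\label{mod}
\mathcal W(Q)z_j'=(w_z,\partial_zQ_j)+z_j'(\epsilon,\partial_z^2Q_j)+o(\cN^2)=(L\epsilon,\partial_z^2Q_j)+o(\cN).
\end{equation}
Since $L_0\partial_zQ=0$, we have $a_j'=o(\cN)$. Also $|F'|\le C\cN F$. Hence $\cN'=o(\cN)$.

\step{3}{A virial identity}
Let
\[
I=\int z\,\big(e+\tfrac12\rho\big)\,dx-\mathcal W(Q)\sum_jz_j .
\]
The derivative of the integral is $(U_z,w_z)-\frac12\|w\|_{L^2}^2$. By the first equality in \eqref{mod}, the terms $(\partial_zQ_j,w_z)$ cancel in $I'$. Thus $I'=\mathcal Q(\epsilon)+o(\|\epsilon\|_{H^2}^2+\cN^2)$, where
\[
\mathcal Q(\epsilon)=(\epsilon_{zz},L\epsilon)-\tfrac12\|L\epsilon\|_{L^2}^2-\frac1{\mathcal W(Q)}\sum_j(L\epsilon,\partial_z^2Q_j)(\epsilon,\partial_z^2Q_j).
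\]
By scaling, $(\dot Q,\partial_z^2Q)=-\frac14M(Q)$. So for a single soliton,
\[
\mathcal Q(\dot Q)=-2(\dot Q,\partial_z^2Q)-\tfrac12M(Q)=0 .
\]
The part of $\mathcal Q(f)$ with constant coefficients is at most $-\frac12\|(1-\Delta)f\|_{L^2}^2$. Set $\|f\|_{\rm loc}=\sum_j\|e^{-|x-z_je_1|/2}f\|_{L^2}$. We obtain
\[
\mathcal Q(\epsilon)\le-\tfrac12\|(1-\Delta)\epsilon^\perp\|^2_{L^2}+C\big(\|\epsilon^\perp\|_{H^2}+\cN\big)\|\epsilon^\perp\|_{\rm loc}+o(\cN^2).
\]
By \eqref{rad}, there is $\kappa>0$ such that, for small $\alpha$,
\begin{equation}\label{virial}
I'\le-\kappa\cN^2+C\|\epsilon^\perp\|_{\rm loc}^2 .
\end{equation}

\step{4}{Local decay on average}
Given $\eta>0$, we claim that there is $T\ge1$ such that, for small $\alpha$,
\begin{equation}\label{rage}
\frac1T\int_t^{t+T}\frac{\|\epsilon^\perp\|_{\rm loc}^2}{\cN^2}\le\eta\qquad(t\ge0).
\end{equation}
Otherwise there are counterexamples with $T_n\to\infty$ and $\alpha_n\to0$. Fix $j$ and consider the curves $t\mapsto\epsilon(t,\cdot+z_j(t)e_1)/\cN(t)$. They are bounded in $H^1$ and uniformly Lipschitz in $H^{-2}$, so they lie in a compact space for locally uniform weak convergence. Average the Dirac masses at their time translates over the intervals of length $T_n$. In the limit we get a probability measure invariant under time translations. By \eqref{mod} and $\cN'=o(\cN)$, it is carried by bounded cylindrical solutions of
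\[
f_t=\partial_zL_0f+\gamma\,\partial_zQ,\qquad(f,\partial_zQ)=0,\qquad\gamma=(L_0f,\partial_z^2Q)/\mathcal W(Q).
\]
Decompose $f(0)$ spectrally, as in the proof of Theorem \ref{liouville}. The components $f_\theta\in H^1$ are cylindrical, orthogonal to $\partial_zQ$, and satisfy $i\omega_\theta f_\theta=\partial_zL_0f_\theta+\gamma_\theta\partial_zQ$.

If $\omega_\theta\ne0$, Corollary \ref{noeig} shows that $f_\theta=\gamma_\theta\partial_zQ/(i\omega_\theta)$, so $f_\theta=0$. If $\omega_\theta=0$, then $L_0f_\theta=-\gamma_\theta Q$. The kernel of $L_0$ is spanned by the derivatives of $Q$ \cite{We85,Kw}, so $f_\theta=\gamma_\theta\dot Q$. Hence $f(0)$ is almost surely a multiple of $\dot Q$.

Up to $o(1)$, the $j$-th term of $\|\epsilon^\perp\|_{\rm loc}/\cN$ is a weakly continuous function of the value of the curve, and this function vanishes on multiples of $\dot Q$. So the averages in \eqref{rage} tend to $0$, a contradiction.

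\step{5}{Conclusion}
Fix $\eta$ small, then $T$, then $\alpha$ so small that $\cN$ varies at most by a factor $2$ on intervals of length $T$. Let $I_n=I(nT)$ and $\cN_n=\cN(nT)$. By \eqref{virial} and \eqref{rage}, there is $\kappa'>0$ such that
\begin{equation}\label{rec}
I_{n+1}\le I_n-\kappa'\cN_n^2 .
\end{equation}

From now on $o(\cdot)$ refers to $t\to\infty$. By \eqref{cone}, $z_j=o(t)$, so $\cN^2\ge F\ge e^{-o(t)}$. Expand $I$ around $R$. Each $Q_j$ contributes exactly $z_j\mathcal W(Q)$ to the integral. We have $\sum_{j\ne l}(\partial_zQ_j,Q_l)=0$ and $(\partial_zR,\epsilon)=0$. Using the equation for $Q$, we are left with
\[
|I|\le C\int|z|\Big(\sum_{j\ne l}Q_j^2Q_l+G|\epsilon|+|\nabla\epsilon|^2+\epsilon^2+|\epsilon|^3\Big).
\]
For each $\lambda>0$, the region $|z|\le\lambda t$ contributes at most $C\lambda t\cN^2$. The rest is exponentially small by \eqref{tails}. Hence $|I|\le o(t)\cN^2$, and \eqref{rec} gives
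\[
I_{n+1}\le I_n-\tfrac4n|I_n|\qquad\text{for large }n .
\]
If $I_n<0$ for some large $n$, then $|I_n|$ grows at least like $n^4$, which contradicts $|I_n|\le Cn$. So $0\le I_n\le Cn^{-4}$ for large $n$, and \eqref{rec} gives $\cN(t)\le Ct^{-2}$. Since $|z_j'|\le C\cN$, the $z_j$ are bounded. Then $F$ is bounded below, which contradicts $F\le\cN^2\to0$. \qed

\begin{thebibliography}{99}

\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod, G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov--Kuznetsov solitons}, Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Cambridge J. Math. 1 (2013).

\bibitem{ES} W. Eckhaus, P. Schuur, \emph{The emergence of solitons of the Korteweg--de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. 5 (1983).

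\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko, K. Yang, \emph{Asymptotic stability of solitary waves of the 3D quadratic Zakharov--Kuznetsov equation}, Amer. J. Math. 145 (2023).

\bibitem{FFMP} J. Faya, P. Figueroa, C. Mu\~noz, F. Poblete, \emph{Uniqueness of quasimonochromatic breathers for the generalized Korteweg--de Vries and Zakharov--Kuznetsov models}, arXiv:2404.09100.

\bibitem{Fr} X. Friederich, \emph{Non dispersive solutions of the generalized KdV equations are typically multi-solitons}, arXiv:2007.01577.

\bibitem{GGM} L. Gassot, P. G\'erard, P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\RR^n$}, Adv. in Math. Suppl. Stud. 7A (1981).

\bibitem{GH} A. Gr\"unrock, S. Herr, \emph{The Fourier restriction norm method for the Zakharov--Kuznetsov equation}, Discrete Contin. Dyn. Syst. 34 (2014).

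\bibitem{HK} S. Herr, S. Kinoshita, \emph{Subcritical well-posedness results for the Zakharov--Kuznetsov equation in dimension three and higher}, arXiv:2001.09047.

\bibitem{HmK} T. Hmidi, S. Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005).

\bibitem{Ki} S. Kinoshita, \emph{Global well-posedness for the Cauchy problem of the Zakharov--Kuznetsov equation in 2D}, arXiv:1905.01490.

\bibitem{KRS} C. Klein, S. Roudenko, N. Stoilov, \emph{Numerical study of soliton stability, resolution and interactions in the 3D Zakharov--Kuznetsov equation}, Physica D 423 (2021).

\bibitem{KV} P. Kuchment, B. Vainberg, \emph{On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials}, Comm. Partial Differential Equations 25 (2000).

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\RR^n$}, Arch. Ration. Mech. Anal. 105 (1989).

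\bibitem{LM} C. Laurent, Y. Martel, \emph{Smoothness and exponential decay of $L^2$-compact solutions of the generalized KdV equations}, Comm. Partial Differential Equations 28 (2003).

\bibitem{MM0} Y. Martel, F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation}, J. Math. Pures Appl. 79 (2000).

\bibitem{MM1} Y. Martel, F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001).

\bibitem{MMPP} A. J. Mendez, C. Mu\~noz, F. Poblete, J. C. Pozo, \emph{On local energy decay for large solutions of the Zakharov--Kuznetsov equation}, Comm. Partial Differential Equations 46 (2021).

\bibitem{PV} D. Pilod, F. Valet, \emph{Asymptotic stability of a finite sum of solitary waves for the Zakharov--Kuznetsov equation}, arXiv:2312.17721.

\bibitem{RV} F. Ribaud, S. Vento, \emph{Well-posedness results for the three-dimensional Zakharov--Kuznetsov equation}, SIAM J. Math. Anal. 44 (2012).

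\bibitem{Ta} T. Tao, \emph{Two remarks on the generalised Korteweg--de Vries equation}, Discrete Contin. Dyn. Syst. 18 (2007).

\bibitem{Va} F. Valet, \emph{Asymptotic $K$-soliton-like solutions of the Zakharov--Kuznetsov type equations}, arXiv:2005.08518.

\bibitem{We83} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).

\bibitem{We85} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).

\bibitem{ZK} V. E. Zakharov, E. A. Kuznetsov, \emph{On three-dimensional solitons}, Sov. Phys. JETP 39 (1974).

\end{thebibliography}

\end{document}
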